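\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{defn}{Definition}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}{Open Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\all}{\mathrm{all}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\fp}{fp}

\begin{document}

\title{Almost-Exponential Running Time Lower Bounds for Strong Inapproximability of Shortest Vector and Minimum Distance\\ (via an Agreement Theorem for Sparse Tables)}
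\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\gamma\ge 1$, we reduce 3-SAT with $n$ clauses to $\gamma$-approximate \textsc{Minimum Distance} on codes of length $(\gamma n)^{1+o(1)}$, and to $\gamma$-approximate Euclidean \textsc{Shortest Vector} on lattices of rank at most $(\gamma^2n)^{1+o(1)}$. Under the Satisfiability Hypothesis, which says that 3-SAT has no $2^{n^{1-\Omega(1)}}$-time algorithm, this rules out the following for all constants $c,\eps>0$ for which the displayed exponents are positive:
\begin{itemize}
\item approximating Euclidean \textsc{Shortest Vector} in rank $N$ within any constant, or any factor $N^{o(1)}$, in time $2^{N^{1-\eps}}$;
\item approximating Euclidean \textsc{Shortest Vector} or \textsc{Closest Vector} within $N^c$ in time $2^{N^{1-2c-\eps}}$;
\item approximating \textsc{Minimum Distance} or \textsc{Nearest Codeword} in length $N$, over any fixed finite field, within $N^c$ in time $2^{N^{1-c-\eps}}$.
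\end{itemize}
Up to $\eps$, the first and third bounds match known algorithms, and the second matches the cost of the Goldreich--Goldwasser protocol. Factors $N^{1/2-\eps}$ and $N^{1-\eps}$ were recently shown to be NP-hard by Hair and Sahai. To our knowledge, no reduction of almost linear size was known for \textsc{Shortest Vector} or \textsc{Minimum Distance} even for large constant factors.

The reduction uses neither the PCP theorem nor gap amplification. It rests on an agreement theorem for sparse tables with signed entries. From this theorem we build a linear sketch of length $h^{1+o(1)}$ whose correctness is certified by linear equations: every solution with at most $h$ nonzero entries is the exact sketch of a sparse vector.
\end{abstract}

\section{Introduction}

Given a linear code or a lattice, how short can a nonzero element be? Both versions of this question are basic in the theory of hardness of approximation. The lattice version also underlies lattice-based cryptography, where one needs approximation within \emph{large} factors to take nearly \emph{exponential} time. We write $\|\bv\|_0$ for the number of nonzero entries of $\bv$.

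\begin{defn}
In $\gamma$-\textsc{GapMDP} over a field $\K$, the input is a linear code in $\K^N$ and a number $k$. We must accept if some nonzero codeword has $\|\bv\|_0\le k$, and reject if all nonzero codewords have $\|\bv\|_0>\gamma k$.

In $\gamma$-\textsc{GapSVP}$_p$, the input is an integer lattice of rank $N$ and a number $k$. We must accept if some nonzero lattice vector has $\|\bv\|_p^p\le k$, and reject if all nonzero lattice vectors have $\|\bv\|_p^p>\gamma^pk$.
\end{defn}

Large factors and large running times have so far been obtained separately. Both problems have long been known to be hard for every constant $\gamma$~\cite{DMS03,Khot05,HR12}. Very recently, Hair and Sahai~\cite{HS26} proved NP-hardness for $\gamma=N^{1-\eps}$ for codes and $\gamma=N^{1/2-\eps}$ for Euclidean lattices. These reductions enlarge the instance by a polynomial, so the time lower bounds they give have the form $2^{N^{\delta}}$ for some $\delta>0$. Reductions of linear size are known for \emph{some} constant $\gamma>1$, for codes~\cite{SV19} and for $p>2$~\cite{AS18,AGMZ25}. For $p=2$, the reduction in~\cite{AS18} needs a gadget such as a lattice of exponential kissing number; see~\cite{BGR24} for the difficulties in constructing one.

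Manurangsi~\cite[Section 10]{Man20} asked whether the two kinds of hardness can be had together, in both the parameterized and the exponential-time setting. He pointed out that large gaps were obtained by tensoring an instance with itself, which squares its size, and he asked for a reduction that creates the gap in one step. His question was posed under Gap-ETH. The Exponential Time Hypothesis has since been reported to be false, through algorithms with running time $2^{n^{1-o(1)}}$ (see~\cite{MIT26}). The Satisfiability Hypothesis (SH) of Stearns and Hunt~\cite{SH90}, stated as Conjecture~\ref{conj:sh} below, is unaffected. Under SH, the question is whether a large gap can be created at almost linear size.

\subsection{Our Contribution}

We show that it can, and that a gap of $\gamma$ costs only a factor $\gamma^{1+o(1)}$ in size.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm with the following behavior. It receives a 3-CNF formula $\Phi$ with $n$ clauses and an integer $\gamma\ge1$. In time $\poly(\gamma n)$ it outputs an integer $k$ and a nonempty list of integer matrices, each with $N$ columns, where
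\[
k\le n\cdot 2^{O(L^{0.9})},\qquad N\le \gamma n\cdot 2^{O(L^{0.9})},\qquad L=\lceil\log_2(\gamma n)\rceil .
\]
\begin{itemize}
\item (Completeness) If $\Phi$ is satisfiable, then for every listed $\bA$ there is $\bv\in\Z^N$ with $\bA\bv=0$ and $\|\bv\|_0\le k$ that is nonzero over every field. For at least three quarters of the list, $\bv$ also satisfies $\|\bv\|_2^2\le k$.
\item (Soundness) If $\Phi$ is unsatisfiable, then for every listed $\bA$ and every field $\K$, each nonzero $\bv\in\K^N$ with $\bA\bv=0$ has $\|\bv\|_0>\gamma k$.
\end{itemize}
\end{theorem}

For codes, any one matrix from the list gives a deterministic many-one reduction. For lattices, a random matrix gives a many-one reduction with one-sided error, and trying all matrices gives a deterministic Turing reduction. In the corollaries below, running times omit factors polynomial in the input length.

\paragraph{Minimum Distance.}
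There is an easy $N^c$-approximation in time $2^{O(N^{1-c}\log N)}$: try all supports of size at most $N^{1-c}$, and if none contains a nonzero codeword, return any nonzero codeword. The exponent $1-c$ is optimal for every $c$.

\begin{corollary}\label{cor:mdp}
Assume SH. Fix a finite field and constants $c,\eps>0$ with $c+\eps<1$. Then $N^c$-\textsc{GapMDP} cannot be solved in time $2^{N^{1-c-\eps}}$.
\end{corollary}

\paragraph{Shortest Vector.}
The exact Euclidean problem can be solved in time $2^{O(N)}$~\cite{MV13}. We show that no subpolynomial approximation factor allows the exponent $N$ to be lowered to $N^{1-\eps}$.

\begin{corollary}\label{cor:svp}
Assume SH. Fix $p\in[1,2]$ and constants $c,\eps>0$ with $pc+\eps<1$. Then $N^c$-\textsc{GapSVP}$_p$ cannot be solved in time $2^{N^{1-pc-\eps}}$. In particular, for $\gamma=N^{o(1)}$ and any constant $\eps>0$, $\gamma$-\textsc{GapSVP}$_p$ cannot be solved in time $2^{N^{1-\eps}}$. Under randomized SH, the bounds stated for $p=2$ hold for every fixed finite $p>2$.
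\end{corollary}

For $p=2$ and $c>0$ we know of no matching algorithm, but there is a reason for the exponent $1-2c$. For $\gamma\ge2$, the Goldreich--Goldwasser protocol~\cite{GG00} certifies NO instances with two messages and verification time $2^{O(N/\gamma^2)}$; see~\cite{ABB23}. A reduction with $N/\gamma^2\le n^{1-\eps}$ would therefore give two-message proofs of unsatisfiability that are verified in time $2^{O(n^{1-\eps})}$. No such proofs are known.

\paragraph{Nearest Codeword and Closest Vector.}
These problems ask for the distance from a target to the code or lattice. They are at least as hard as the homogeneous problems~\cite{GMSS99}.

\begin{corollary}\label{cor:cvp}
Corollaries~\ref{cor:mdp} and~\ref{cor:svp} also hold for approximating \textsc{Nearest Codeword} and \textsc{Closest Vector}, respectively.
\end{corollary}

\paragraph{Dependence on $k$.}
When the vectors have $N$ coordinates, exhaustive search takes time $N^{O(k)}$. Even very coarse approximation does not save a power of $k$.

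\begin{corollary}\label{cor:param}
Assume SH, and fix a small constant $\eps>0$. No $N^{k^{1-\eps}}$-time algorithm solves $N^{1-\eps}$-\textsc{GapMDP} over a fixed finite field, or $N^{1/2-\eps}$-\textsc{GapSVP}$_2$.
\end{corollary}

Here we do not allow an arbitrary factor $T(k)$ in the running time. So we answer the exponential-time form of Manurangsi's question up to $N^{o(1)}$ in the exponent, but not its parameterized form.

\subsection{Other Related Works}

Polynomial-factor NP-hardness of \textsc{Closest Vector} was obtained in 2026 by OpenAI, and Song improved the factor to $N^{1/2-\eps}$. We refer to~\cite{HS26} for these results and for the longer history. Wan~\cite{Wan26} proved deterministic NP-hardness of Euclidean \textsc{Shortest Vector} for every constant factor. Lossless expanders are a standard way to sketch sparse vectors~\cite{BGIKS08}. In that setting the sketch is assumed to come from a sparse vector, whereas our sketch must certify this itself.

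\subsection{Organization}

Section~\ref{sec:overview} outlines the proof and Section~\ref{sec:prelim} collects our tools. The agreement theorem is proved in Section~\ref{sec:agr} and applied in Sections~\ref{sec:sketch} and~\ref{sec:global}. We prove Theorem~\ref{thm:main} in Section~\ref{sec:red} and the corollaries in Section~\ref{sec:cor}. Section~\ref{sec:open} lists open questions.

\section{Proof Overview}\label{sec:overview}

\subsection{The Reduction}

We first turn $\Phi$ into identities among a tuple $w$ of low-degree polynomials. The tuple is read through \emph{local views} $\pi_z(w)$, where $z$ ranges over $n^{1+o(1)}$ positions and each view has $n^{o(1)}$ bits.

The usual next step is to give each position a table with one entry for each possible view. The honest vector has a single $1$ in each table, and linear equations say that neighboring tables have equal marginals. This is expensive for a homogeneous problem. A solution can live inside a single table, with all marginals zero. That solution must have weight above $\gamma n$, so the table needs more than $\gamma n$ entries. With about $n$ tables, the length is at least $\gamma n^2$.

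We avoid this cost by letting all positions share their tables. The pair $(z,\pi_z(w))$ is treated as a single \emph{item}, and the honest vector becomes a sparse table on a huge space of items. This table is never written down. We record only its images under $n^{o(1)}$ linear hash functions, each with $(\gamma n)^{1+o(1)}$ values. (In this overview, $\gamma\le\poly(n)$.) These hashed tables are the coordinates of our code.

\subsection{Soundness as an Agreement Theorem}

Take a nonzero solution of weight at most $\gamma k$. We decode it in three steps.
\begin{enumerate}
\item The hashed tables are the exact images of sparse tables of items (Theorem~\ref{thm:sketch}).
\item Those tables are an exact linear combination of the honest tables of at most $\gamma n^{o(1)}$ tuples $w$ (Theorem~\ref{thm:global} and Section~\ref{sec:sound}).
\item Some hashed tables record the position, three polynomial values, and a fingerprint of the view with $\gamma n^{o(1)}$ possible values. The fingerprint separates some $w$ from all the other tuples at most positions. A violated identity cannot cancel there, so $w$ satisfies all identities.
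\end{enumerate}

The first two steps use the same statement (Theorem~\ref{thm:agr}). Suppose sparse tables are given on many quotients of a space $Q$, and they agree wherever they can be compared. If the quotient maps are nearly injective on small sets, and a gluing condition holds for single points, then the tables come from one sparse table on $Q$.

For the first step we apply this recursively, lowering the dimension by a factor $1-\eta$ each time. The useful fact is that a linear condenser that is lossless on sets of size $|Q|^{1-O(\eta)}$ stays lossless modulo \emph{every} subspace of dimension $O(\eta\dim Q)$. This lets us put arbitrary prescribed linear maps into the sketch. For the second step we apply the theorem to one tensor factor of the space of polynomials at a time.

\paragraph{Relation to Previous Proofs.}
Tables with signed entries and equal marginals are the super-assignments of Dinur, Kindler, Raz and Safra~\cite{DKRS03}. The work closest to ours is~\cite{HS26}. It uses the expansion bound of Kalev and Ta-Shma~\cite{KT22} to show that most labels of a sparse table avoid collisions, follows a label along the resulting matchings, and produces one integer matrix for all fields. Our proof shares these three features. Our argument with triangles is related to the transitivity arguments in~\cite{RS97,Man20} and to tensor code testing~\cite{BS06,Vid15}. The arithmetization is standard~\cite{BFLS91,PS94}. The new parts are the exact decomposition in Theorem~\ref{thm:agr}, the self-certifying sketch, and the sharing of tables among positions. These are responsible for the size bound.

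\section{Preliminaries}\label{sec:prelim}

\subsection{Tables and Lossless Families}

Two unrelated fields appear. Entries of tables lie in an arbitrary field $\K$. The sets indexing the entries are vector spaces over a prime field $\F=\F_q$. We fix $\eps_0=10^{-5}$.

A \emph{table} on a finite set $Q$ is a function $\mu:Q\to\K$. Its \emph{image} under a map $\varphi$ is the table $\varphi_*\mu(y)=\sum_{x:\varphi(x)=y}\mu(x)$. We write $\mathbf 1_x$ for the table with a single $1$ at $x$. A map \emph{isolates} a point $x$ of a set $X$ if no other point of $X$ has the same image.

\begin{defn}
A finite family of maps $(\pi_\alpha)$ on $Q$ is \emph{$(h,\eps)$-lossless} if $\E_\alpha|\pi_\alpha(X)|\ge(1-\eps)|X|$ for every $X\subseteq Q$ with $|X|\le h$. The index $\alpha$, called the \emph{seed}, is uniformly random.
\end{defn}

\begin{obs}\label{obs:basic}
Let $(\pi_\alpha)$ be $(h,\eps)$-lossless, with $h\ge2$ and $\eps<1/2$.
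\begin{enumerate}
\item[(a)] If $|X|\le h$, the expected number of points of $X$ not isolated by $\pi_\alpha$ is at most $2\eps|X|$.
\item[(b)] Two distinct points have the same image with probability at most $2\eps$.
\item[(c)] If $\|\mu\|_0\le h$ and $(\pi_\alpha)_*\mu=0$ for all $\alpha$, then $\mu=0$.
\item[(d)] Following each $\pi_\alpha$ by an $(h,\eps')$-lossless family with an independent seed gives an $(h,\eps+\eps')$-lossless family.
\end{enumerate}
\end{obs}

\begin{proof}
At most $2(|X|-|\pi_\alpha(X)|)$ points are not isolated, which gives (a). Part (b) is the case $|X|=2$. For (c), an isolated point of $\supp\mu$ gives a nonzero entry of the image. For (d), apply the second bound to the set $\pi_\alpha(X)$.
\end{proof}

We need two lossless families. For $\alpha\in\F$, let
\[
J_\alpha:\F[X]_{<\kappa}\to\F^s,\qquad J_\alpha f=\bigl(f(\alpha),f'(\alpha),\dots,f^{(s-1)}(\alpha)\bigr).
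\]
The next lemma is a variant of the theorem of Kalev and Ta-Shma~\cite{KT22}. Appendix~\ref{app:kt} proves it by their method.

\begin{lemma}\label{lem:kt}
For every finite-dimensional $\F$-space $V$, the family $(J_\alpha\otimes\mathrm{id}_V)_{\alpha\in\F}$ is $(2^s/q,\ (s+1)\kappa/q)$-lossless.
\end{lemma}

The second family is the condenser of Guruswami, Umans and Vadhan~\cite{GUV09}, in the linear form noted by Cheraghchi~\cite{Che10}.

\begin{lemma}\label{lem:guv}
Let $q\ge10^5$ be prime, $0<\eta\le1/10$ and $e=\lceil15/\eta\rceil$. For all integers $D\le q^7$ and $t\ge e/\eta$, one can construct in time $\poly(q^e,t)$ a family of $q^e$ linear maps $\F^D\to\F^t$ that is $(q^{(1-2\eta)t},\eps_0)$-lossless.
\end{lemma}

\begin{proof}
If $t\ge D$, use an injection for every seed. Otherwise let $a=\lceil D/e\rceil$, $b=\lfloor t/e\rfloor$ and $u=q^{e-15}$. Find an irreducible $P\in\F_{q^e}[Y]$ of degree $a$~\cite{Sho90}. Theorem~3.3 of~\cite{GUV09} states that the maps
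\[
f\mapsto\bigl((f^{u^j}\bmod P)(\alpha)\bigr)_{0\le j<b},\qquad\alpha\in\F_{q^e},
\]
on $\F_{q^e}[Y]_{<a}$ are $(u^b,\ (a-1)(u-1)b/q^e)$-lossless. They are $\F$-linear because $u$ is a power of $q$. The domain contains a copy of $\F^D$, and the range embeds in $\F^t$. The loss is at most $Dt/q^{15}\le1/q\le\eps_0$. Finally, $\log_q(u^b)\ge(1-15/e)(t-e)\ge(1-2\eta)t$.
\end{proof}

From now on, \emph{condenser} means a family given by Lemma~\ref{lem:guv}.

\subsection{The Satisfiability Hypothesis}

\begin{conjecture}[SH~\cite{SH90}]\label{conj:sh}
For every constant $\eps>0$, no deterministic algorithm decides satisfiability of 3-CNF formulas with $n$ clauses in time $2^{O(n^{1-\eps})}$.
\end{conjecture}

This form is equivalent to the original one, and to the form in which $n$ counts variables~\cite{MIT26}. \emph{Randomized SH} is the same statement for bounded-error randomized algorithms.

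\section{Main Agreement Theorem}\label{sec:agr}

Let $Q$ be a finite vector space with three families of subspaces $(A_\alpha)$, $(B_\beta)$ and $(C_\zeta)$. The letter of a seed indicates its family. We write $Q_\alpha=Q/A_\alpha$, $Q_{\alpha\beta}=Q/(A_\alpha+B_\beta)$, and so on. Points of $Q_\alpha$ and $Q_\beta$ \emph{agree} if they have the same image in $Q_{\alpha\beta}$. We use the same word for tables, and for the other pairs of families.

\begin{defn}
The three families are \emph{$H$-good} if the following hold.
\begin{itemize}
\item[(G1)] Take the quotient of $Q$ by one subspace, or by the sum of two subspaces from different families. On this quotient, further reduction modulo the members of any family not yet used is $(H,\eps_0)$-lossless.
\item[(G2)] Let $\cB$ and $\cC$ contain at least a $0.9$ fraction of the seeds $\beta$ and $\zeta$, respectively. Suppose points $y_\beta\in Q_\beta$ and $z_\zeta\in Q_\zeta$ agree for all $(\beta,\zeta)\in\cB\times\cC$. Then there is $x\in Q$ such that, for at least a $0.8$ fraction of all $\beta$, we have $\beta\in\cB$ and $x$ has image $y_\beta$.
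\end{itemize}
\end{defn}

\begin{theorem}\label{thm:agr}
Let $h\ge1$ and let the families be $3h$-good. Suppose that for all seeds we are given tables $\mu_\alpha,\mu_\beta,\mu_\zeta$ on $Q_\alpha,Q_\beta,Q_\zeta$, each with at most $h$ nonzero entries. If every two tables from different families agree, then all of them are images of one table $\mu$ on $Q$ with $\|\mu\|_0\le2h$.
\end{theorem}

\begin{proof}
Let $n_1,n_2,n_3$ be the average support sizes in the three families, and let $\Gamma=n_1+n_2+n_3$. We prove the following claim.
\begin{quote}
If the tables agree, all supports have size at most $3h$, and $\Gamma>0$, then there are $x\in Q$ and $c\in\K$ such that subtracting the images of $c\mathbf 1_x$ lowers $\Gamma$ by at least $2$.
\end{quote}
The theorem follows by repetition. Subtraction preserves agreement, and initially $\Gamma\le3h$. So there are at most $1.5h$ steps, no support ever exceeds $2.5h$, and we end with $\Gamma=0$. We take $\mu$ to be the sum of the subtracted tables.

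\paragraph{Matchings.}
Say that $x\in\supp\mu_\alpha$ and $y\in\supp\mu_\beta$ are \emph{matched} if they agree and each is isolated in its own support by the map to $Q_{\alpha\beta}$. This is a partial matching. Matched points have equal entries, since both equal the entry of the common image. Define matchings for the other pairs of families in the same way.

If $x$ is isolated, its image has a nonzero entry, so $x$ agrees with some $y\in\supp\mu_\beta$. If $x$ is still unmatched, this $y$ is not isolated. Distinct isolated points $x$ give distinct points $y$. By (G1) and Observation~\ref{obs:basic}(a), the expected number of unmatched points in $\supp\mu_\alpha$ is therefore at most $2\eps_0(n_1+n_2)\le2\eps_0\Gamma$. The same bound holds for every ordered pair of families. In particular $n_2,n_3\le n_1+2\eps_0\Gamma$, so $n_1\ge\Gamma/4$.

\paragraph{Triangles.}
Fix $(\alpha,\beta,\zeta)$. A point in one of the three supports is \emph{closed} if it has a partner in each of the other two, and these partners are matched to each other. Suppose $x\in\supp\mu_\alpha$ is not closed. Then one of four things happens:
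\begin{itemize}
\item $x$ has no partner $y$ in $\supp\mu_\beta$;
\item $x$ has no partner $z$ in $\supp\mu_\zeta$;
\item $y$ has no partner $z'$ in $\supp\mu_\zeta$;
\item $z\ne z'$, in which case $z$ is not isolated by the map $Q_\zeta\to Q_{\alpha\beta\zeta}$.
\end{itemize}
The maps in the last case form a $(3h,2\eps_0)$-lossless family, and matchings are injective. So the expected number of points of $\supp\mu_\alpha$ that are not closed is at most $3\cdot2\eps_0\Gamma+4\eps_0\Gamma=10\eps_0\Gamma$. The same holds for the other two supports.

\paragraph{Following one point.}
Choose independent seeds $\alpha_0,\beta_0,\alpha,\beta,\zeta$. For $x_0\in\supp\mu_{\alpha_0}$, let $y_\beta$ and $z_\zeta$ denote its partners, and let $x_\alpha$ denote the partner of $y_{\beta_0}$, whenever these exist. Consider four conditions:
\begin{gather*}
x_0\text{ is closed at }(\alpha_0,\beta,\zeta),\qquad x_0\text{ is closed at }(\alpha_0,\beta_0,\zeta),\\
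y_{\beta_0}\text{ is closed at }(\alpha,\beta_0,\zeta),\qquad z_\zeta\text{ is closed at }(\alpha,\beta,\zeta).
\end{gather*}
In turn, they imply that the pairs $(y_\beta,z_\zeta)$, $(y_{\beta_0},z_\zeta)$, $(x_\alpha,z_\zeta)$ and $(x_\alpha,y_\beta)$ are matched. Since matchings are injective, the expected number of $x_0$ that fail some condition is at most $40\eps_0\Gamma\le160\eps_0n_1<0.01n_1$. Hence we can fix $\alpha_0,\beta_0,x_0$ so that $x_\alpha,y_\beta,z_\zeta$ exist and are pairwise matched with probability at least $0.99$ over $(\alpha,\beta,\zeta)$. All of these points have the entry $c=\mu_{\alpha_0}(x_0)\ne0$.

\paragraph{Finding $x$.}
Let $\cB$ be the set of $\beta$ such that $y_\beta$ is matched to $x_\alpha$ for at least a $0.9$ fraction of $\alpha$. Define $\cC$ in the same way from $z_\zeta$. Let $\cA$ be the set of $\alpha$ such that $x_\alpha$ is matched to $y_\beta$ for at least a $0.9$ fraction of $\beta$. By Markov's inequality, each of these sets has density at least $0.9$.

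For $\beta\in\cB$ and $\zeta\in\cC$, the points $y_\beta$ and $z_\zeta$ have the same image in $Q_{\alpha\beta\zeta}$ for at least a $0.8$ fraction of $\alpha$. By Observation~\ref{obs:basic}(b) on $Q_{\beta\zeta}$, they agree. So (G2) gives a point $x$ with image $y_\beta$ for at least a $0.8$ fraction of $\beta$.

For $\zeta\in\cC$, the points $x$ and $z_\zeta$ have the same image in $Q_{\beta\zeta}$ for all those $\beta$. Hence $x$ has image $z_\zeta$, by Observation~\ref{obs:basic}(b) on $Q_\zeta$. Likewise $x$ has image $x_\alpha$ for every $\alpha\in\cA$, as witnessed by at least a $0.7$ fraction of $\beta$.

Subtracting the image of $c\mathbf 1_x$ removes one point from each of these supports, and adds at most one point to every other support. Thus $\Gamma$ drops by at least $0.8+0.6+0.8>2$.
\end{proof}

\section{Soundness Analysis I: From Sketches to Tables}\label{sec:sketch}

Let $\psi_t:\F^D\to\F^d$ be a list of surjective linear maps, and for each $t$ let $\nu_t$ be a table on $\F^d\cong\F^D/\ker\psi_t$. We call these tables \emph{consistent} if, for all $t,t'$, the tables $\nu_t$ and $\nu_{t'}$ have the same image on $\F^D/(\ker\psi_t+\ker\psi_{t'})$. Consistency is a system of homogeneous linear equations with integer coefficients. The images of any table on $\F^D$ are consistent. We now construct lists for which the converse holds for sparse tables.

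\begin{theorem}\label{thm:sketch}
Let $q,\eta,e$ be as in Lemma~\ref{lem:guv}, and let $\sigma=\lceil7\ln q/\eta\rceil$. Let $h\ge1$, and let $d,D$ be integers with
\[
e/\eta\le d\le D\le q^7\qquad\text{and}\qquad q^{(1-8\eta)d}\ge3\cdot2^\sigma h .
\]
Given $R\ge1$ linear maps $\varphi_1,\dots,\varphi_R:\F^D\to\F^d$, one can construct a list of at most $R(4q^{3e})^\sigma$ surjective linear maps $\psi_t:\F^D\to\F^d$, in time polynomial in this bound, such that:
\begin{enumerate}
\item[(i)] every $\varphi_i$ factors through some $\psi_t$;
\item[(ii)] if tables $\nu_t$ are consistent and $\|\nu_t\|_0\le h$ for all $t$, then there is a table $\mu$ on $\F^D$ with $\|\mu\|_0\le2^\sigma h$ and $(\psi_t)_*\mu=\nu_t$ for all $t$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\sigma(D)$ be the number of iterations of $D\mapsto\max\{d,D-\lceil\eta D\rceil\}$ needed to reach $d$. Since $(1-\eta)^\sigma q^7\le1$, we have $\sigma(D)\le\sigma$. We prove by induction the bounds $R(4q^{3e})^{\sigma(D)}$ on the list and $2^{\sigma(D)}h$ on the support. For $D=d$ the list consists of the identity map.

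Now let $D>d$, $Q=\F^D$ and $b=\min\{D-d,\lceil\eta D\rceil\}$. Then $1\le b\le2\eta D$. Take a condenser $Q\to\F^{D-b}$, and choose a $b$-dimensional subspace $K_\alpha$ in the kernel of each of its $q^e$ maps.

\paragraph{Losslessness in every quotient.}
Let $U\le Q$ be any subspace of dimension at most $2b$. We claim that
\begin{equation}\label{eq:quot}
\text{the maps }Q/U\to Q/(U+K_\alpha)\text{ are }(q^{(1-8\eta)D},\eps_0)\text{-lossless.}
\end{equation}
Let $X\subseteq Q/U$ have size at most $q^{(1-8\eta)D}$. Its full preimage $\widetilde X\subseteq Q$ has size
\[
|X||U|\le q^{(1-8\eta)D+2b}\le q^{(1-2\eta)(D-b)}.
\]
So on average $\widetilde X$ meets at least $(1-\eps_0)|X||U|$ cosets of $K_\alpha$. A coset of $U+K_\alpha$ contains at most $|U|$ cosets of $K_\alpha$, and~\eqref{eq:quot} follows. Note that $q^{(1-8\eta)D}$ is at least $3\cdot2^\sigma h$ and at least $q^b$.

\paragraph{Three copies of $(K_\alpha)$ are good.}
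Condition (G1), with $H=3\cdot2^\sigma h$, follows from~\eqref{eq:quot}. For (G2), let $y_\beta$ and $z_\zeta$ be given. If $\beta,\beta'\in\cB$, then $y_\beta$ and $y_{\beta'}$ coincide modulo $K_\beta+K_{\beta'}+K_\zeta$ for every $\zeta\in\cC$. By~\eqref{eq:quot} and Observation~\ref{obs:basic}(b), they coincide modulo $K_\beta+K_{\beta'}$.

Call $(\beta,\beta',\beta'')$ \emph{dependent} if the images of $K_\beta$ and $K_{\beta'}$ in $Q/K_{\beta''}$ share a nonzero vector. In that case, reduction modulo $K_{\beta'}$ at least halves the image of $K_\beta$, which is a set of size at most $q^b$. By~\eqref{eq:quot}, a random triple is dependent with probability at most $2\eps_0$. So we can fix $\beta,\beta'\in\cB$ for which at most a $0.1$ fraction of $\beta''$ give a dependent triple.

Since $y_\beta$ and $y_{\beta'}$ coincide modulo $K_\beta+K_{\beta'}$, some $x\in Q$ has both as images. For $\beta''\in\cB$, the difference of $x$ and $y_{\beta''}$ in $Q/K_{\beta''}$ lies in the images of both $K_\beta$ and $K_{\beta'}$. It is therefore zero unless the triple is dependent. This proves (G2).

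\paragraph{The list.}
For each $i\le R$, choose a $b$-dimensional subspace $N_i\le\ker\varphi_i$. This is possible because $b\le D-d$. Consider the indexed collection of all $K_\alpha$ and all $N_i$. Call two members $U,U'$ \emph{linked} if at least one of them is a $K_\alpha$. For each linked pair, fix a condenser $Q/(U+U')\to\F^d$.

For each member $U$, apply the induction hypothesis to $Q/U$. The prescribed maps are those of the condensers of all linked pairs containing $U$, together with the map induced by $\varphi_i$ when $U=N_i$. Our list is the union of the resulting lists, viewed as maps on $Q$. Property (i) is clear. The total number of prescribed maps is at most $q^{3e}+2Rq^{2e}+R\le4q^{3e}R$, which gives the bound on the list.

\paragraph{Decoding.}
Let $h'=2^{\sigma(D)-1}h$. By induction, the tables belonging to $U$ are images of a table $\mu_U$ on $Q/U$ with $\|\mu_U\|_0\le h'$. Let $U,U'$ be linked. Each map of their condenser factors through a map in the list of $U$, and also through one in the list of $U'$. By consistency, it sends $\mu_U$ and $\mu_{U'}$ to the same table. By Observation~\ref{obs:basic}(c), applied to a difference with at most $2h'$ nonzero entries, $\mu_U$ and $\mu_{U'}$ have the same image on $Q/(U+U')$.

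Theorem~\ref{thm:agr} now gives a table $\mu$ on $Q$ with $\|\mu\|_0\le2h'$ and with image $\mu_{K_\alpha}$ for every $\alpha$. Finally, consider the difference between $\mu_{N_i}$ and the image of $\mu$ on $Q/N_i$. It has at most $3h'$ nonzero entries, and its image on every $Q/(N_i+K_\alpha)$ is zero. By~\eqref{eq:quot}, it is zero. So every $\mu_U$, and hence every $\nu_t$, is an image of $\mu$.
\end{proof}

\section{Soundness Analysis II: From Tables to Polynomials}\label{sec:global}

\subsection{Parameters}

Recall that $L=\lceil\log_2(\gamma n)\rceil$. We assume that $L$ exceeds a large absolute constant. Otherwise we decide $\Phi$ directly and output $k=1$ with the matrix $(0)$ or $(1)$. Set
\[
\ell=2^{\lceil L^{0.35}\rceil},\quad \kappa=3\ell,\quad s=4L,\quad r=\lceil L^{1/3}\rceil,\quad g=\Bigl\lceil\frac{\log_2(3n)}{r\log_2\ell}\Bigr\rceil,\quad m=rg,\quad M=m+g,
\]
and let $q$ be a prime in $[\kappa L^3,2\kappa L^3]$. Then $g=O(L^{0.32})$ and $M=O(L^{0.65})$, so
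\begin{equation}\label{eq:par}
s^r\le\ell,\qquad(s+1)^g\le\ell,\qquad\ell^m\ge3n,\qquad q^M\le3n\,\ell^r(6L^3)^mq^g\le n\cdot2^{O(L^{0.7})}.
\end{equation}

\subsection{Local Views}

Let
\[
W=\F^{\ell^2}\otimes\F[X_1]_{<\kappa}\otimes\dots\otimes\F[X_m]_{<\kappa}
\]
be the space of $\ell^2$-tuples of polynomials of individual degree less than $\kappa$. Applying a map $J_\alpha$ to every variable would leave $s^m$ numbers per polynomial, too many for Theorem~\ref{thm:sketch}. So we split the variables into $g$ blocks of size $r$ and compress each block once more.

There is one \emph{node} for each variable and one for each block, $M$ in all. Each node has a family of surjective linear maps indexed by $\alpha\in\F$.
\begin{itemize}
\item A variable node has the maps $J_\alpha:\F[X_i]_{<\kappa}\to\F^s$.
\item A block node has maps $(\F^s)^{\otimes r}\to\F^{s+1}$. Identify the coordinates of $(\F^s)^{\otimes r}$ with the coefficients of a polynomial $f\in\F[X]_{<s^r}$, so that the coordinate involving no derivatives is the coefficient of $X^{s^r-1}$. The map outputs this coefficient together with $J_\alpha f$.
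\end{itemize}
By Lemma~\ref{lem:kt}, each of these families, tensored with any identity map, is $(2^{3L},\eps_0/M)$-lossless.

A \emph{shape} is a set $S$ of nodes that contains a block only if it contains all variables of that block. A node $u\notin S$ is \emph{ready} if $S+u:=S\cup\{u\}$ is a shape. Let $Q_S$ be the space obtained from $W$ by applying maps at the nodes of $S$; it does not depend on the seeds. For a ready node $u$ we have maps $\pi_{u,\alpha}:Q_S\to Q_{S+u}$. Distinct ready nodes act on distinct tensor factors, so their maps commute. Each $z\in\F^S$ therefore defines a surjective map $\pi_z:W\to Q_S$. We write $\all$ for the shape containing every node.

A shape is \emph{small} if it has at most two ready nodes. Adding a ready node makes at most one new node ready, so $S+u$ is small whenever $S$ is. The nodes outside a shape are its ready nodes and the blocks of its ready variables. Hence there are at most $(M+1)^2$ small shapes, and each has $\dim Q_S\le\ell^2\kappa^2s^{2r}(s+1)^g\le9\ell^7$.

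For a small shape $S$, the \emph{item space} is $I_S=\F^S\times Q_S$. Its dimension lies between $\ell^2$ and $q^7$. For a ready node $u$ and $\alpha\in\F$, define the affine map
\[
\lambda_{u,\alpha}:I_S\to I_{S+u},\qquad\lambda_{u,\alpha}(z,y)=\bigl((z,\alpha),\pi_{u,\alpha}(y)\bigr).
\]

\begin{theorem}\label{thm:global}
Let $1\le H\le2^{2L}$. For every small shape $S$, let $\mu_S$ be a table on $I_S$ with $\|\mu_S\|_0\le H$. Suppose that
\begin{equation}\label{eq:sum}
\mu_{S+u}=\sum_{\alpha\in\F}(\lambda_{u,\alpha})_*\mu_S\qquad\text{for every small $S$ and ready $u$.}
\end{equation}
Then there is a table $\mu$ on $W$ with $\|\mu\|_0\le2^MH$ such that $\mu_S(z,\cdot)=(\pi_z)_*\mu$ for every small $S$ and every $z\in\F^S$.
\end{theorem}

\begin{proof}
By downward induction on $|S|$, we define a table $\mu_z$ on $Q_S$ for every shape $S$ and every $z\in\F^S$, such that
\[
\|\mu_z\|_0\le2^{M-|S|}H\qquad\text{and}\qquad(\pi_{u,\alpha})_*\mu_z=\mu_{(z,\alpha)}\ \text{ for all ready $u$ and all $\alpha$.}
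\]
The table for the empty shape is then the required $\mu$. For small $S$ we take $\mu_z=\mu_S(z,\cdot)$, and the second condition is~\eqref{eq:sum}.

If $S$ is not small, choose three ready nodes $u_1,u_2,u_3$. The kernels of their maps are three families of subspaces of $Q_S$. The maps are surjective and act on different tensor factors, so the quotients in Section~\ref{sec:agr} are $Q_{S+u_1}$, $Q_{S+u_1+u_2}$, and so on. Since $3\cdot2^MH\le2^{3L}$, condition (G1) holds with threshold $3\cdot2^MH$.

For (G2), let $P$ be the map on the factor of $u_2$ that lists the outputs for all seeds in $\cB$. Define $P'$ from $u_3$ and $\cC$ in the same way. Both are injective by Observation~\ref{obs:basic}(b). Consider the array of the common images of $y_\beta$ and $z_\zeta$, indexed by $\cB\times\cC$. Omitting the other tensor factors from the notation, it lies in
\[
\operatorname{im}(P\otimes\mathrm{id})\cap\operatorname{im}(\mathrm{id}\otimes P')=\operatorname{im}(P\otimes P').
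\]
So it equals $(P\otimes P')x$ for some $x\in Q_S$. Since $P'$ is injective, $x$ has image $y_\beta$ for every $\beta\in\cB$.

By induction, the tables for the extensions of $z$ by two different nodes agree: both have as image the table for the extension by both nodes. Theorem~\ref{thm:agr} gives $\mu_z$, with the required support bound and the required images at $u_1,u_2,u_3$. For any other ready node $u$, the table $(\pi_{u,\alpha})_*\mu_z-\mu_{(z,\alpha)}$ has image zero under every map of $u_1$, because the maps commute. By Observation~\ref{obs:basic}(c), it is zero.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:red}

We use the following arithmetization, proved in Appendix~\ref{app:arith}.

\begin{lemma}\label{lem:arith}
From $\Phi$ one can construct, in time $\poly(\gamma n)$, a nonempty list of at most $\ell^2$ identities in unknowns $P_1,\dots,P_{\ell^2}\in\F[X_1,\dots,X_m]$. Each has one of the forms
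\[
P_a=P_b+P_c,\qquad P_a=P_bP_c,\qquad P_a=P_b|_{X_i=\xi},\qquad P_a=P^*,
\]
where $\xi\in\F$ and $P^*$ is an explicit polynomial of individual degree less than $\kappa$. The identities have a solution in $W$ if and only if $\Phi$ is satisfiable.
\end{lemma}

\subsection{The Matrices}

Let $\eta=1/\lceil L^{0.1}\rceil$, and let $e$ and $\sigma$ be as in Theorem~\ref{thm:sketch}. Set
\[
T=(M+1)^2q^{e+5}(4q^{3e})^\sigma,\qquad k=8Tq^{M+g},\qquad h=\gamma k,\qquad H=2^\sigma h.
\]
Let $d$ be the least integer such that
\begin{equation}\label{eq:d}
q^{(1-8\eta)d}\ge q^{e/\eta+5}H .
\end{equation}
Both $\sigma$ and $e\log q$ are $O(L^{0.45})$, so $T=2^{O(L^{0.9})}$. By~\eqref{eq:par}, $k\le n2^{O(L^{0.9})}$ and $H\le\gamma n2^{O(L^{0.9})}\le2^{2L}$. Since $\eta L\le L^{0.9}$, we also have $q^d\le\gamma n2^{O(L^{0.9})}$. In particular $d\le\ell^2$. Since $H\ge q^M$, we have $d\ge M+e/\eta+5$.

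\paragraph{Prescribed maps.}
We prescribe two kinds of maps on the item spaces.

First, for each small $S$ and ready $u$, fix a condenser $(\theta_j)$ from $I_{S+u}$ to $\F^d$. We prescribe the maps $\theta_j$ on $I_{S+u}$ and the affine maps $\theta_j\circ\lambda_{u,\alpha}$ on $I_S$.

Second, fix a condenser $(\fp_j)$ from $Q_{\all}$ to $\F^{d-M-3}$, whose outputs we call fingerprints. Let $\iota$ be an identity. Let $X_i$ be the variable substituted in $\iota$, with $i=1$ if there is none, and let $u$ be its block. Let $S_\iota$ be the small shape that omits only the nodes $i$ and $u$. Write $z\in\F^M$ as $(z',\alpha,\beta)$, where $z'\in\F^{S_\iota}$, $\alpha=z_i$ and $\beta=z_u$. Let $\bar z\in\F^m$ consist of the seeds of the variable nodes.

Every node map keeps the coordinate that involves no derivatives. So fixed coordinates of $\pi_{z'}(w)$ contain the restriction of each polynomial of $w$ to the line through $\bar z$ in direction $i$. Hence there is a linear map $\val_{\iota,\alpha}:Q_{S_\iota}\to\F^3$ such that $\val_{\iota,\alpha}(\pi_{z'}w)$ lists the at most three values of unknowns needed to test $\iota$ at $\bar z$. For all $\alpha,\beta,j$ we prescribe on $I_{S_\iota}$ the linear map
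\[
\chi_{\iota,\alpha,\beta,j}(z',y)=\bigl(z',\ \val_{\iota,\alpha}(y),\ \fp_j(\pi_{u,\beta}\pi_{i,\alpha}y)\bigr).
\]
Its target space has dimension $d-2$, and we embed it in $\F^d$.

\paragraph{Coordinates.}
Each item space has at most $(2q+M+\ell^2q^2)q^e\le q^{e+5}$ prescribed maps. Apply Theorem~\ref{thm:sketch} to their linear parts, and let $(\psi_{S,t})_t$ be the list obtained for $I_S$. A vector $\bv$ consists of one table $\nu_{S,t}$ on $\F^d$ for each pair $(S,t)$. There are at most $T$ tables, so $N\le Tq^d\le\gamma n2^{O(L^{0.9})}$.

Each prescribed map $\varphi$ on $I_S$ can be written as $\varphi'\circ\psi_{S,t}$ for some $t$ and some affine $\varphi'$. Fix such a choice and let $[\varphi]=\varphi'_*\nu_{S,t}$. Each entry of $[\varphi]$ is a sum of entries of $\bv$.

\paragraph{Equations.}
For a \emph{shift} $\rho\in W$, the rows of $\bA_\rho$ express the following conditions.
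\begin{enumerate}
\item[(E1)] For each small $S$, the tables $(\nu_{S,t})_t$ are consistent.
\item[(E2)] For each small $S$, ready $u$ and seed $j$, we have $[\theta_j]=\sum_{\alpha}[\theta_j\circ\lambda_{u,\alpha}]$.
\item[(E3)] The entry of $[\chi_{\iota,\alpha,\beta,j}]$ at $(z',a,f)$ is zero whenever the values $a-\val_{\iota,\alpha}(\pi_{z'}\rho)$ violate $\iota$ at $\bar z$, where $z=(z',\alpha,\beta)$.
\end{enumerate}

The shift is needed only for the bound on $\|\bv\|_2$. It ranges over a multiset on which every nontrivial additive character of $W$ has average at most $q^{-d}$ in absolute value. We use the powering construction of~\cite{AGHP92}. Take the smallest extension of $\F$ with at least $q^d\dim W$ elements, and for each pair $x,y$ in it let $\rho=(\operatorname{Tr}(x^iy))_{0\le i<\dim W}$. The average of a nontrivial character is the probability that $x$ is a root of a fixed nonzero polynomial of degree less than $\dim W$, which is at most $q^{-d}$. Since $\dim W\le\ell^2q^m$, there are $\poly(\gamma n)$ shifts. The algorithm outputs all the matrices $\bA_\rho$, and it runs in time $\poly(\gamma n)$.

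\subsection{Completeness}

Let $w_0\in W$ solve the identities, and let $w=w_0+\rho$. Define tables with integer entries by
\[
\mu_S=\sum_{z\in\F^S}\mathbf 1_{(z,\pi_zw)},\qquad\nu_{S,t}=(\psi_{S,t})_*\mu_S .
\]
These satisfy (E1) and~\eqref{eq:sum}, and hence (E2). They satisfy (E3) because $w-\rho$ solves the identities. The resulting vector has $\|\bv\|_0\le Tq^M\le k$. The maps $\chi_{\iota,\alpha,\beta,j}$ keep $z'$, so $[\chi_{\iota,\alpha,\beta,j}]$ has an entry equal to $1$. Thus $\bv$ is nonzero over every field.

It remains to bound $\|\bv\|_2^2$ for a random shift. Fix $\psi=\psi_{S,t}$. Then $\|\nu_{S,t}\|_2^2$ is the number of pairs $z,\tilde z\in\F^S$ such that
\begin{equation}\label{eq:coll}
\psi(z-\tilde z,\ \pi_zw-\pi_{\tilde z}w)=0 .
\end{equation}
Fix $z$. At most $q^g$ choices of $\tilde z$ have the same seeds as $z$ at all variable nodes. For every other $\tilde z$, we have $z_i\ne\tilde z_i$ at some variable node $i$. By Hermite interpolation, $(J_{z_i},J_{\tilde z_i})$ maps $\F[X_i]_{<\kappa}$ onto $\F^{2s}$. The remaining node maps are surjective. So if $w$ is uniform in $W$, then $(\pi_zw,\pi_{\tilde z}w)$ is uniform in $Q_S^2$.

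Let $U=\psi(\{0\}\times Q_S)$. For such $\tilde z$ and uniform $w$, the event~\eqref{eq:coll} has probability $1/|U|$ if $\psi(z-\tilde z,0)\in U$, and probability zero otherwise. Since $\psi$ is surjective, the induced map $\F^S\to\F^d/U$ is surjective. So the first case occurs for at most $q^{|S|-d}|U|$ choices of $\tilde z$, and the probabilities sum to at most $q^{|S|-d}\le1$.

The event~\eqref{eq:coll} is a system of affine equations in $\rho$. Its indicator is an average of characters multiplied by roots of unity. So passing from uniform $\rho$ to our multiset changes its probability by at most $q^{-d}$, and this adds at most $1$ to the sum over $\tilde z$. Altogether,
\[
\E_\rho\|\bv\|_2^2\le Tq^M(q^g+2)\le k/4 .
\]
By Markov's inequality, $\|\bv\|_2^2\le k$ for at least three quarters of the shifts.

\subsection{Soundness}\label{sec:sound}

Fix $\rho$ and $\K$. Let $\bv\in\K^N$ be nonzero, with $\bA_\rho\bv=0$ and $\|\bv\|_0\le h=\gamma k$. We show that $\Phi$ is satisfiable.

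By (E1) and Theorem~\ref{thm:sketch}, there are tables $\mu_S$ with $\|\mu_S\|_0\le H$ and $\nu_{S,t}=(\psi_{S,t})_*\mu_S$. Thus $[\varphi]=\varphi_*\mu_S$ for every prescribed map $\varphi$ on $I_S$.

The difference of the two sides of~\eqref{eq:sum} has at most $(q+1)H\le q^{(1-2\eta)d}$ nonzero entries. By (E2), its image under every $\theta_j$ is zero. So~\eqref{eq:sum} holds, and Theorem~\ref{thm:global} gives a table $\mu$ on $W$. Let $X=\supp\mu$. This set is nonempty because $\bv\ne0$, and $|X|\le2^MH\le2^{3L}$.

By Observation~\ref{obs:basic}(d), the family $(\pi_z)_{z\in\F^M}$ is $(2^{3L},\eps_0)$-lossless. Every point of $X$ isolated by $\pi_z$ gives a nonzero entry of $(\pi_z)_*\mu$. Therefore
\[
H\ge\|\mu_{\all}\|_0=\sum_{z\in\F^M}\|(\pi_z)_*\mu\|_0\ge(1-2\eps_0)\,q^M|X| .
\]
With~\eqref{eq:d}, this gives $|X|\le2H/q^M\le q^{(1-2\eta)(d-M-3)}$. So $X$ is small enough for the fingerprints, and the family $(\fp_j\circ\pi_z)_{z,j}$ loses at most a $2\eps_0$ fraction of $X$ on average. By Observation~\ref{obs:basic}(a), some $w\in X$ is isolated by $\fp_j\circ\pi_z$ for at least a $1-4\eps_0$ fraction of the pairs $(z,j)$.

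Take such a pair and any identity $\iota$, and write $z=(z',\alpha,\beta)$ as above. The entry of $[\chi_{\iota,\alpha,\beta,j}]$ at
\[
\bigl(z',\ \val_{\iota,\alpha}(\pi_{z'}w),\ \fp_j(\pi_zw)\bigr)
\]
equals $\mu(w)\ne0$, since no other element of $X$ has this fingerprint at $z$. By (E3), the tuple $w-\rho$ satisfies $\iota$ at $\bar z$.

Thus $w-\rho$ satisfies each identity at more than half of the points of $\F^m$. The difference of the two sides of an identity has total degree less than $2\kappa m\le q/2$. By the Schwartz--Zippel lemma, it is the zero polynomial. By Lemma~\ref{lem:arith}, $\Phi$ is satisfiable. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{From the Main Theorem to Running Time Lower Bounds}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:mdp}]
Choose a rational $c'$ with $c<c'<c+\eps$, and apply Theorem~\ref{thm:main} with $\gamma=\lceil n^{c'/(1-c')}\rceil$. The reduction runs in polynomial time, and $N\le n^{1/(1-c')+o(1)}$. So $N^c\le\gamma$ for large $n$, and $N^{1-c-\eps}\le n^{1-\Omega(1)}$. Running the supposed algorithm on the kernel of any listed matrix decides $\Phi$ in time $2^{n^{1-\Omega(1)}}$, contradicting SH.
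\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:svp}]
Choose $\gamma$ as above, with $pc$ in place of $c$. For each listed $\bA$, compute in polynomial time a basis of the lattice $\{\bv\in\Z^N:\bA\bv=0\}$, which has rank at most $N$. Discard the lattice if it is zero. For integer vectors and $1\le p\le2$ we have $\|\bv\|_0\le\|\bv\|_p^p\le\|\bv\|_2^2$. So if $\Phi$ is satisfiable, some lattice has a nonzero vector with $\|\bv\|_p^p\le k$. If not, all nonzero vectors of all the lattices have $\|\bv\|_p^p>\gamma k\ge N^{pc}k$. Running the supposed algorithm on every lattice contradicts SH.

The statement for factors $N^{o(1)}$ follows by using $\eps/2$ for both $c$ and $\eps$. For finite $p>2$, Regev and Rosen~\cite{RR06} give a randomized polynomial-time reduction from the Euclidean problem that loses an arbitrarily small constant factor in the gap. It applies a linear embedding, so it preserves the rank. The loss is absorbed by increasing $c$ slightly.
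\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cvp}]
We use the reduction of~\cite{GMSS99}. Let $b_1,b_2,\dots$ be a basis. The minimum distance of a code is the minimum over $i$ of the distance from $b_i$ to the span of the other basis vectors. For a lattice the same holds, with the span replaced by the lattice generated by $2b_i$ and the other basis vectors. Neither reduction increases $N$ or changes the approximation factor.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:param}]
Take $\gamma=n^a$ for a large enough integer constant $a$, so that $\gamma\ge N^{1-\eps}$ for large $n$. Then $N=\poly(n)$ and $k\le n^{1+o(1)}$, so $N^{k^{1-\eps}}\le2^{n^{1-\eps+o(1)}}$. Now argue as in the proofs of Corollaries~\ref{cor:mdp} and~\ref{cor:svp}.
\end{proof}

\section{Conclusion and Open Questions}\label{sec:open}

Under SH, we have determined the time needed to approximate \textsc{Minimum Distance} within any factor $N^c$, and Euclidean \textsc{Shortest Vector} within any factor $N^{o(1)}$, up to $N^{o(1)}$ in the exponent. Our reduction loses a factor $2^{O(\log^{0.9}n)}$ even when the gap is constant.

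\begin{problem}
For every constant $\gamma$, does 3-SAT reduce to $\gamma$-\textsc{GapSVP}$_2$ in rank $O(n)$?
\end{problem}

In our instances $k$ is at least the size of the formula, so they say nothing about algorithms that may spend arbitrary time in $k$. The parameterized question therefore stands.

\begin{problem}[\cite{Man20}]
Can \textsc{Minimum Distance} or \textsc{Shortest Vector} be approximated within some constant in time $T(k)\cdot N^{o(k)}$, for some function $T$?
\end{problem}

Finally, for lattices and polynomial factors our bound matches an interactive proof, and not an algorithm.

\begin{problem}
For $0<c<1/2$, can $N^c$-\textsc{GapSVP}$_2$ be solved in time $2^{N^{1-\Omega(1)}}$?
\end{problem}

\appendix

\section{Proof of Lemma~\ref{lem:kt}}\label{app:kt}

We may assume that $V\ne0$ and $(s+1)\kappa<q$. Identify $V$ with an extension field $\F'$ of $\F$. Then $\F[X]_{<\kappa}\otimes V=\F'[X]_{<\kappa}$, and $J_\alpha\otimes\mathrm{id}_V$ is given by the same formula as $J_\alpha$.

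Let $\mathcal X$ be a set of at most $2^s/q$ polynomials. There are at most $2^s$ points $(\alpha,J_\alpha f)$ with $\alpha\in\F$ and $f\in\mathcal X$. Since $\binom{2s+2}{s+1}>2^s$, some nonzero $P_0\in\F'[X,Y_0,\dots,Y_{s-1}]$ of total degree at most $s+1$ vanishes on all of them. For $P$ of total degree at most $s+1$, write $P[f]=P(X,f,f',\dots,f^{(s-1)})$. This is a univariate polynomial of degree at most $(s+1)\kappa<q$. Hence $P_0[f]=0$ for all $f\in\mathcal X$.

As long as $P_j$ involves some $Y_i$, take the largest such $i$ and let $P_{j+1}=\partial P_j/\partial Y_i$. This is nonzero because $s+1<q$. The sequence ends with a nonzero polynomial in $X$ alone. So each $f\in\mathcal X$ has a least index $j(f)\ge1$ with $P_{j(f)}[f]\ne0$. Call $f$ \emph{regular at $\alpha$} if $P_{j(f)}[f](\alpha)\ne0$. Each $f$ is regular at all but $(s+1)\kappa$ seeds. It suffices to show that $J_\alpha$ is injective on the elements of $\mathcal X$ that are regular at $\alpha$.

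Let $f$ be regular at $\alpha$. The vector $J_\alpha f$ determines all the values $P_j[f](\alpha)$. It therefore determines $j=j(f)$, the first index at which this value is nonzero. Write $P_j=\partial P_{j-1}/\partial Y_i$. Differentiating the identity $P_{j-1}[f]=0$ a total of $t\ge1$ times gives
\[
P_j[f]\cdot f^{(i+t)}+R_t\bigl(X,f,f',\dots,f^{(i+t-1)}\bigr)=0,
\]
where $R_t$ depends only on $P_{j-1}$ and $t$. Since $P_j[f](\alpha)\ne0$, induction on $t$ shows that $J_\alpha f$ determines every derivative of $f$ at $\alpha$. The degree of $f$ is less than the characteristic, so these derivatives determine $f$. \qed

\section{Proof of Lemma~\ref{lem:arith}}\label{app:arith}

Fix $G\subseteq\F$ with $|G|=\ell$. Repeating literals if necessary, assume that each clause has exactly three literal occurrences. Since $\ell^m\ge3n$, we can assign the occurrences to distinct points of $G^m$. Let $b(z)\in\{0,1\}$ be the value that makes the literal at $z$ true, and let $b(z)=0$ at unused points. Let $\omega$ permute the occurrences of each variable cyclically, and let $\tau$ permute the three occurrences in each clause cyclically. Both fix the unused points. Then $\Phi$ is satisfiable if and only if some $f:G^m\to\F$ satisfies
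\begin{equation}\label{eq:grid}
f\circ\omega=f\qquad\text{and}\qquad(f-b)\,(f\circ\tau-b\circ\tau)\,(f\circ\tau^2-b\circ\tau^2)=0 .
\end{equation}
Indeed, a satisfying assignment extended by zeros gives such an $f$. Conversely, given $f$, set a variable to true exactly when $f=1$ on its occurrences. Every clause has an occurrence with $f=b$, and that literal is true.

\paragraph{Routing.}
Call a permutation of $G^m$ an \emph{$i$-move} if it changes only coordinate $i$. Every permutation $\vartheta$ of $G^m$ is a composition of moves in the directions $1,2,\dots,m,\dots,2,1$. For $m=1$ this is trivial. For $m>1$, form a bipartite multigraph on two copies of $G^{m-1}$, with one edge for each $z$, joining the last $m-1$ coordinates of $z$ to those of $\vartheta(z)$. This graph is $\ell$-regular, so we can find a proper edge coloring with color set $G$ in polynomial time. First change the first coordinate of each $z$ to the color of its edge. Each color class is a permutation of $G^{m-1}$; carry these out recursively and in parallel. A final $1$-move sets the first coordinate to its target.

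Apply this to $\omega$, $\tau$ and $\tau^2$, introducing one unknown function for each move. Then~\eqref{eq:grid} becomes two pointwise equations together with $O(m)$ equations $f_1=f_0\circ\vartheta$, where $\vartheta$ is an $i$-move for some $i$. Such an equation can be written as
\[
f_1(z)-\sum_{\xi\in G}\mathbf 1[\vartheta(z)_i=\xi]\cdot f_0(z_1,\dots,z_{i-1},\xi,z_{i+1},\dots,z_m)=0\qquad(z\in G^m).
\]

\paragraph{Polynomial identities.}
Replace each known function by its interpolating polynomial of individual degree less than $\ell$, and each unknown function by an unknown polynomial. Each of the $O(m)$ equations now says that some expression $E$ vanishes on $G^m$. Here $E$ is built with $O(\ell)$ sums, products and substitutions.

Let $\delta_\xi$ be the Lagrange polynomial on $G$ that equals $1$ at $\xi$, and let
\[
\Lambda_iE=\sum_{\xi\in G}\delta_\xi(X_i)\cdot E|_{X_i=\xi}.
\]
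Then $\Lambda_1\cdots\Lambda_mE$ is the polynomial of individual degree less than $\ell$ that equals $E$ on $G^m$. So $E$ vanishes on $G^m$ exactly when $\Lambda_1\cdots\Lambda_mE=0$.

Introduce an unknown for each explicit polynomial and each intermediate result, and require each final result to be zero. This gives $O(m^2\ell)\le\ell^2$ unknowns and identities of the stated forms. We add unused unknowns to reach exactly $\ell^2$.

Any solution restricts to a solution of~\eqref{eq:grid}. Conversely, given a solution of~\eqref{eq:grid}, use the interpolating polynomials of the unknown functions. Within $E$, each product has at most three factors of individual degree less than $\ell$. The steps of $\Lambda_i$ leave degree less than $\ell$ in $X_i$ and do not raise the other degrees. So all intermediate results have individual degree less than $3\ell=\kappa$, and we obtain a solution in $W$. \qed

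\end{document}
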